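# Baxter's free energy of the chiral Potts model from a factorized L-operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's formula for the free energy of the solvable $N$-state chiral Potts model, for every $N$ and throughout the physical region. The trace of a factorized difference L-operator gives a closed system of functional relations. We show that the Perron–Frobenius solution of this system has no zeros in a fixed sector at any temperature. This replaces the analyticity hypotheses of the earlier derivations. We also show that the finite-size correction is exponentially small and that $N$ eigenvalues of the transfer matrix are asymptotically equal in modulus.

## 1 Introduction

In [BPA], Baxter, Perk and Au-Yang found a solution of the star–triangle relation with spins in $\mathbf Z/N\mathbf Z$ whose rapidities, for $N\ge3$, lie on a curve of genus greater than one. Baxter obtained its free energy in three ways: from the star–triangle relation [B88], from functional relations [B90], and from inversion relations [B03]. These derivations assume analyticity properties, or assume where the zeros of an eigenvalue lie and which terms can be dropped. The assumptions are read off at low temperature. They are not automatic: in the closely related superintegrable chain, the ground state changes by a level crossing before the critical point is reached [AMP].

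For $N=2$ the formula is Onsager's [O]. The free energy of the six-vertex model has been established rigorously through the Bethe equations [K], [DGHMT], [DKKMT], and the critical points with $N=3,4$ reduce to that model. For $N\ge3$ away from criticality we know of no proof.

Our L-operator has the same form as that of Hasegawa's paper [H]. One writes an L-operator as a sum of terms "intertwining vector $\times$ covector $\times$ shift". Its traces are then commuting difference operators, and calculations with them reduce to determinants of the intertwining vectors. Hasegawa treats one site and obtains Ruijsenaars' operators. We take many sites and let the shifts act on $\mathbf Z/N\mathbf Z$. The L-operator for this case and its functional relations are older than [H]; they are due to Bazhanov–Stroganov [BS] and Baxter–Bazhanov–Perk [BBP]. Every eigenvalue satisfies these relations, so the question to be answered is: "which solution belongs to the positive eigenvector?"

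Section 2 recalls the model and derives the basic relation from the factorized L-operator (Proposition 1). Section 3 forms the fused eigenvalues. The new step is in Section 4, where we show that the fused Perron–Frobenius eigenvalues have no zeros in a sector of angle $2\pi/N$ (Theorem 2). This rests on one inequality (Lemma 1), which says that the correction terms in the fusion relations are exponentially small on the axis of the sector, at all temperatures. Section 5 deduces Baxter's formula (Theorem 3, the main result). Section 6 lists what remains open, and Lemma 1 is proved in the Appendix.

Two further ideas are borrowed. Solving fusion relations in strips of analyticity is the method of Klümper and Pearce [KP]. Following the positive eigenvector by continuity from a trivial limit goes back to Yang and Yang [YY], and is combined with a priori estimates in [DGHMT].

## 2 Review of the model and its factorized L-operator

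### 2.1 The model

Let $N\ge2$, $\omega=e^{2\pi i/N}$, $\omega^{1/2}=e^{\pi i/N}$, $0<k<1$ and $k'=\sqrt{1-k^2}$. A rapidity is a triple $(x,y,\mu)$ such that, with $\lambda=\mu^N$ and $t=xy$,
$$kx^N=1-k'/\lambda,\qquad ky^N=1-k'\lambda,\qquad\text{hence}\quad k^2t^N=1+k'^2-k'(\lambda+\lambda^{-1}).\tag{1}$$
For two rapidities $p,q$, the weights are the $N$-periodic functions given by $W_{pq}(0)=\overline W_{pq}(0)=1$ and
$$\frac{W_{pq}(n)}{W_{pq}(n-1)}=\frac{\mu_p}{\mu_q}\,\frac{y_q-\omega^nx_p}{y_p-\omega^nx_q},\qquad
\frac{\overline W_{pq}(n)}{\overline W_{pq}(n-1)}=\mu_p\mu_q\,\frac{\omega x_p-\omega^nx_q}{y_q-\omega^ny_p}.\tag{2}$$
The spins sit on the square lattice. Horizontal edges carry $W_{pq}$ and vertical edges carry $\overline W_{pq}$, evaluated at the difference of the two spins.

For real $\theta$, define $\chi\in(0,\pi)$ by $\cos\chi=k\cos\theta$ and put
$$x=e^{i(\theta-\chi)/N},\qquad y=e^{i(\theta+\chi)/N},\qquad \mu=e^{i(\chi-\pi/2)/N}\Big(\frac{\sin\chi+k\sin\theta}{k'}\Big)^{1/N}.$$
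This is a rapidity. The *physical region* is $\theta_p<\theta_q<\theta_p+\pi$. The functions $\theta\pm\chi$ are increasing, and $\theta\mapsto\theta+\pi$ sends $(x,y,\mu)$ to $(y,\omega x,1/\mu)$. So in this region the arguments of $x_p,x_q,y_p,y_q,\omega x_p$ increase in this order. Writing the differences in (2) as sines, one finds that all weights are positive. The partition function per site $\kappa(\theta_p,\theta_q)$ therefore exists, is independent of boundary conditions, and is continuous in the weights. The limit $k'\to0$ is zero temperature, and $k\to0$ gives the critical model of [FZ].

The substitution $(\theta_p,\theta_q)\mapsto(\theta_q,\theta_p+\pi)$ changes $(W(n),\overline W(n))$ into $(\overline W(n),W(-n))$, which rotates the lattice. The substitution
$$(\theta_p,\theta_q)\mapsto(-\pi-\theta_q,\,-\pi-\theta_p)\tag{3}$$
changes them into $(W(-n),\overline W(n))$, which reflects it. Both preserve $\kappa$. By rotations and continuity, it suffices to find $\kappa$ for
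$$-\pi<\theta_p<\theta_q<0.$$
We fix $\theta_p\in(-\pi,0)$ from now on. Then
$$|\lambda_p|<1,\qquad |\arg y_p|<\frac{\pi}{2N},\qquad -\frac{2\pi}N<\arg t_p<0,\qquad 2\,\mathrm{Re}\,\lambda_p=k'(1+|\lambda_p|^2).\tag{4}$$
The last relation restates $|y_p|=1$. We let $q$ be complex and usually omit it as a subscript.

For even $L$, the diagonal transfer matrix is
$$T(q)_{\sigma,\sigma'}=\prod_{j\in\mathbf Z/L\mathbf Z}W_{pq}(\sigma_j-\sigma'_j)\,\overline W_{pq}(\sigma_j-\sigma'_{j-1}).$$
In the physical region, $\kappa$ is the limit of the $L$-th root of its Perron–Frobenius eigenvalue. The matrix is unchanged by $\mu\mapsto\omega\mu$. Hence it is a meromorphic function $T(x,y)$ on the compact curve $\mathcal C$ given by $x^N+y^N=k(1+x^Ny^N)$. The weights remain bounded at $x=\infty$ and at $y=\infty$, so the poles of $T$ lie among the zeros of
$$E(q):=\prod_{j=1}^{N-1}(y_p-\omega^jx)(y_p-\omega^jy).$$
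Put $U(x,y)=(\omega x,y)$, $S(x,y)=(y,x)$ and $R=SU$. By (2), $T(p)$ is a cyclic translation and $T(Rp)=1$.

The following consequence of the star–triangle relation is the only result about the model that we quote without proof.

**Theorem 1** ([BPA], [AP]). *For fixed $p$, the matrices $T(q)$, $q\in\mathcal C$, commute with each other.*

### 2.2 The L-operator

On functions of one spin $\sigma$, let $Z$ be multiplication by $\omega^\sigma$ and let $(Xf)(\sigma)=f(\sigma-1)$. Put
$$\mathcal L(t):=\binom{1}{y_pZ}\big(t,\ -y_pZ^{-1}\big)+\mu_p^2\binom{\omega x_p}{tZ}\big(-x_p,\ Z^{-1}\big)\,X,\qquad M(t):=\mathrm{Tr}\,\mathcal L_1(t)\cdots\mathcal L_L(t).$$
Here $\mathcal L_j$ acts on the $j$-th spin. Thus $M(t)$ is a difference operator, polynomial in $t$ of degree at most $L$. The global shift $\mathbf X=X_1\cdots X_L$ commutes with $T(q)$. We set
$$a(q)=\frac{(y_p-x)(\omega t_p-t)}{\omega x_p-x},\qquad \bar a(q)=\frac{(y_p-x)(t_p-t)}{x_p-x},\qquad \alpha(\lambda)=\frac{k'(1-\lambda\lambda_p)^2}{k^2\lambda}.$$
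From (1) one checks that
$$\frac{t_p^N-t^N}{x_p^N-x^N}=\frac{1-\lambda\lambda_p}{k},\qquad (x_p^N-x^N)(x_p^N-y^N)=\frac{k'}{\lambda_p}(t^N-t_p^N),\tag{5}$$
$$\prod_{j=0}^{N-1}a(U^jq)=\prod_{j=0}^{N-1}\bar a(U^jq)=\alpha(\lambda),\qquad \alpha(\lambda)\alpha(1/\lambda)=\lambda_p^2(t^N-t_p^N)^2.\tag{6}$$

**Proposition 1** (cf. [BS], [BBP]).
$$M(t)T(x,y)=a(x,y)^L\,T(x/\omega,y)+\bar a(y,x)^L\,T(x,\omega y),\tag{7}$$
$$T(x,\omega y)=\Big[\frac{\omega\mu_p^2(x_p-x)(x_p-y)}{(y_p-\omega x)(y_p-y)}\Big]^L\,\mathbf X\,T(\omega x,y).\tag{8}$$

**Proof.** A column of $T(x,y)$ is a product of one-spin functions. The $j$-th factor is $f=f_{x,y}(\sigma)=W(\sigma-\sigma'_j)\overline W(\sigma-\sigma'_{j-1})$. With $\xi=\omega^{\sigma'_{j-1}}$ and $\eta=\omega^{\sigma'_j}$, (2) gives
$$(y\xi-y_pZ)(y_p\eta-xZ)f=\mu_p^2(\omega x_p\xi-xZ)(y\eta-x_pZ)Xf.\tag{9}$$
By the factorized form of $\mathcal L$, this says exactly that
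$$(-y\xi,\ 1)\,(\mathcal Lf)\binom1{y\eta}=0.$$
Therefore the matrix $\begin{pmatrix}1&0\\-y\xi&1\end{pmatrix}(\mathcal Lf)\begin{pmatrix}1&0\\y\eta&1\end{pmatrix}$ is upper triangular. Eliminating $Xf$ by (9), we find its diagonal entries:
$$f'=(t-\omega t_p)\frac{y_p\eta-xZ}{\omega x_p\xi-xZ}\,f,\qquad f''=(t-t_p)\frac{y\xi-y_pZ}{y\eta-x_pZ}\,f.$$
The factors $t-\omega t_p$ and $t-t_p$ come from the determinants of the two vectors and of the two covectors in $\mathcal L$. Telescoping the products in (2) gives
$$f'=-\frac\eta\xi\,a(x,y)f_{x/\omega,y},\qquad f''=-\bar a(y,x)f_{x,\omega y}=\frac\xi\eta\,\frac{\omega\mu_p^2(t-t_p)(x_p-x)}{y_p-\omega x}\,Xf_{\omega x,y}.$$
The conjugating matrices of neighbouring sites cancel in the trace, so $M(t)$ sends the column to $\prod_jf'+\prod_jf''$. The factors $\eta/\xi$ cancel around the ring, and $L$ is even. This proves (7). Comparing the two expressions for $f''$ proves (8). $\square$

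Since $T(q)$ is invertible for generic $q$, (7) shows that $M(t)$, $T(q)$ and $\mathbf X$ form a commuting family.

## 3 The fusion relations

Take a common eigenvector with eigenvalues $\tau(t)$, $\Lambda(q)$ and $\omega^Q$. We call $Q$ its charge. Note that $\Lambda(Rp)=1$, so $\Lambda\not\equiv0$. Put
$$z(t)=\omega^Q\big[\omega\mu_p^2(t-t_p)^2\big]^L,\qquad \Lambda^*(q)=\Lambda(Sq)/(y_p-x)^L.$$
Then
$$\begin{aligned}\tau(t)\Lambda(q)&=a(q)^L\Lambda(U^{-1}q)+z(t)\,a(Uq)^{-L}\Lambda(Uq),\\ \tau(t)\Lambda^*(q)&=a(Uq)^L\Lambda^*(Uq)+z(t/\omega)\,a(q)^{-L}\Lambda^*(U^{-1}q).\end{aligned}\tag{10}$$
The first line combines (7) and (8). The second is (7) at $(y,x)$ combined with (8) at $(y/\omega,x/\omega)$.

Write the first line at the points $U^iq$, $i\in\mathbf Z/N\mathbf Z$. It says that $(\Lambda(U^iq))_i$ is a right null vector of a periodic tridiagonal $N\times N$ matrix $\mathcal J(q)$ with diagonal entries $\tau(\omega^it)$. The second line says that $(\Lambda^*(U^iq))_i$ is a left null vector of the same matrix.

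Let $I_r=\{-\frac{r-1}2,-\frac{r-3}2,\dots,\frac{r-1}2\}$, with $I_0$ empty. Let $D_r(s)$ be the $r\times r$ tridiagonal determinant with diagonal entries $\tau(-\omega^js)$, $j\in I_r$, in which the two entries linking $j$ and $j+1$ have product $z(-\omega^js)$. We put $D_0=1$. These polynomials are the fused eigenvalues. The Desnanot–Jacobi identity gives
$$D_r(\omega^{1/2}s)D_r(\omega^{-1/2}s)=D_{r+1}(s)D_{r-1}(s)+\prod_{j\in I_r}z(-\omega^{j-1/2}s).\tag{11}$$
Expanding $\det\mathcal J(q)=0$ and using (6), we obtain
$$D_N(s)=\alpha(\lambda)^L+\alpha(1/\lambda)^L+z(t)D_{N-2}(s),\qquad s=\omega^{1/2}t.\tag{12}$$
We also record two entries of the adjugate matrix:
$$(\mathrm{adj}\,\mathcal J)_{00}=D_{N-1}(t),\qquad (\mathrm{adj}\,\mathcal J)_{01}=\frac{\alpha(\lambda)^L+z(t)D_{N-2}(\omega^{1/2}t)}{a(Uq)^L}.\tag{13}$$

## 4 The dominant solution

### 4.1 The comparison function

Following [B90], we put, for $|\lambda|<1$,
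$$\Delta(\vartheta)=\Big(\frac{1-2k'\cos\vartheta+k'^2}{k^2}\Big)^{1/N},\qquad \langle F(\Delta)\rangle_\lambda=\frac1{2\pi}\int_0^{2\pi}\frac{1+\lambda e^{i\vartheta}}{1-\lambda e^{i\vartheta}}\,F(\Delta(\vartheta))\,d\vartheta .$$
Define $g(t)=g_p(t):=\langle\log(\Delta-t)\rangle_{\lambda_p}$, with the principal logarithm. It is holomorphic off $[\min\Delta,\infty)$, and $e^{g(t)}\sim-t$ at infinity. By (1),
$$\Delta^N-t^N=\frac{k'}{k^2\lambda}(1-\lambda e^{i\vartheta})(1-\lambda e^{-i\vartheta}).\tag{14}$$
Expanding the logarithm of (14) in a Fourier series, we get
$$\exp\sum_{j=0}^{N-1}g(\omega^jt)=\alpha(\lambda)\qquad(|\lambda|<1).\tag{15}$$

Let $\Sigma=\{|\arg s|<\pi/N\}$, and let $\overline\Sigma$ be its closure in the Riemann sphere. Put
$$\rho_r(s)=D_r(s)\exp\Big(-L\sum_{j\in I_r}g(-\omega^js)\Big).$$
For $r\le N-1$ this is holomorphic in $\Sigma$ and continuous on $\overline\Sigma$. For $r=N$ we use it only on $[0,\infty]$. Put also
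$$Y(w)=\mu_p^2(w-\omega^{1/2}t_p)^2\,e^{-g(\omega^{1/2}w)-g(\omega^{-1/2}w)},$$
$$Y_0(s)=Y(s),\qquad Y_r(s)=\prod_{j\in I_r}Y(-\omega^js)\quad(1\le r\le N-1).$$
For $s\in[0,\infty]$, the value $t^N=-s^N$ corresponds in (1) to some $\lambda\in[0,k']$. By (6) and (15),
$$Y_0Y_{N-1}=\frac{\alpha(1/\lambda)}{\alpha(\lambda)}=\Big(\frac{\lambda-\lambda_p}{1-\lambda\lambda_p}\Big)^2.\tag{16}$$
On $[0,\infty]$, the relations (11) and (12) now read
$$\rho_r(\omega^{1/2}s)\rho_r(\omega^{-1/2}s)=\rho_{r+1}(s)\rho_{r-1}(s)+\omega^{Qr}Y_r(s)^L\qquad(1\le r\le N-1),\tag{17}$$
$$\rho_0=1,\qquad \rho_N=1+(Y_0Y_{N-1})^L+\omega^QY_0^L\rho_{N-2}.\tag{18}$$

**Lemma 1.** *For every $0<k<1$ and $r=0,\dots,N-1$, we have $|Y_r|<1$ on $[0,\infty]$.*

The proof is in the Appendix.

**Remark.** If (12) is expanded and used alone, the individual terms $Y(\omega^js)^L$ appear as corrections. The lemma makes no claim about these terms for $j\neq 0$. Working with all the relations (11) means that only the symmetric products $Y_r$ need to be small.

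### 4.2 Absence of zeros

Call an eigenvalue $\tau$ of $M$ of charge $Q$ *regular* if, for $r=1,\dots,N-1$, the function $\rho_r$ has no zero in $\overline\Sigma$ and satisfies $|\rho_r-1|<1/4$ on $[0,\infty]$.

**Theorem 2.** *There is $c>0$, depending on $N$, $k$ and $\theta_p$, such that the following hold for all large even $L$.*

1. *Each charge sector contains exactly one regular eigenvalue, and this eigenvalue is simple.*
2. *For a regular eigenvalue and $1\le r\le N-1$, we have $\rho_r=1+O(e^{-cL})$, uniformly on $[0,\infty]$ and on compact subsets of $\Sigma$.*
3. *The regular eigenvalue of charge $0$ belongs to the Perron–Frobenius vector of $T(q)$, for every physical $q$.*

**Proof.** Keep $\theta_p$ fixed and let $k'$ run from $0$ to its given value. At $k'=0$ we have $\mu_p=0$, $y_p=1$, $\Delta=1$, $g=\log(1-t)$ and $Y_r=0$. The operator $M$ and the functions $Y_r$ are continuous on this closed interval. By Lemma 1 and compactness, there is $c>0$ such that
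$$|Y_r(s)|^L\le\delta:=e^{-cL}$$
for all $r$, all $s\in[0,\infty]$ and all $k'$ in the interval. We fix $L$ so that $\delta$ is small in terms of $N$.

In a given charge sector, the joint eigenvalues of the coefficients of $M(t)$, counted with multiplicity, depend continuously on $k'$. Let $\mathcal S$ be the set of pairs $(k',\tau)$ so obtained. Relations (17) and (18) hold on all of $\mathcal S$; at $k'=0$ this follows by continuity.

*Step 1: the estimate.* Let $u$ be holomorphic in $\Sigma$ and continuous on $\overline\Sigma$. Cauchy's formula in the variable $s^{N/2}$ gives
$$u(s)=\frac N{2\pi}\int_0^\infty\frac{u(\omega^{1/2}s')+u(\omega^{-1/2}s')}{(s/s')^{N/2}+(s'/s)^{N/2}}\,\frac{ds'}{s'}\qquad(s\in\Sigma).\tag{19}$$
For $s>0$ the kernel is positive and has mass $1/2$.

Let $\tau$ be regular. By (18), $|\rho_N-1|\le3\delta$. Let $u_r=\log\rho_r$, with the principal value on $[0,\infty]$. By (17),
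$$u_r(\omega^{1/2}s)+u_r(\omega^{-1/2}s)=u_{r+1}(s)+u_{r-1}(s)+\log\Big(1+\frac{\omega^{Qr}Y_r^L}{\rho_{r+1}\rho_{r-1}}\Big).\tag{20}$$
No multiple of $2\pi i$ occurs, as one sees at $s=0$. The last term has modulus at most $4\delta$. Let $n_r=\max_{[0,\infty]}|u_r|$. Then (19) gives
$$n_r\le\tfrac12(n_{r-1}+n_{r+1})+2\delta,\qquad n_0=0,\qquad n_N\le4\delta .$$
So $n_r-2\delta r(N-r)$ is convex in $r$, and $n_r\le(N^2+4)\delta$. Inserting this bound into (20) and (19) proves assertion 2.

*Step 2: regular points form an open and closed subset of $\mathcal S$.* They form an open set because $\overline\Sigma$ is compact. At a limit of regular points, the bound of Step 1 still holds on $[0,\infty]$. The right side of (17) is then nonzero, so $\rho_r$ has no zero on the boundary of $\overline\Sigma$. By Hurwitz's theorem it has no zero in $\Sigma$. The limit point is therefore regular.

It follows that the total multiplicity of the regular eigenvalues does not depend on $k'$. At $k'=0$ only the first term of $\mathcal L$ survives, and
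$$M(t)=\prod_j\big(t-Z_{j+1}Z_j^{-1}\big).$$
On the $N$ constant configurations the eigenvalue is $(t-1)^L$, and $\rho_r=1$. These configurations give one vector of each charge. Every other eigenvalue vanishes at some $\omega^j\ne1$, so it has $\rho_{N-1}(1)=0$. This proves assertion 1.

*Step 3: the positive eigenvector.* Fix $\theta_q\in(\theta_p,0)$. For $k'>0$ the Perron–Frobenius eigenvalue of $T(q)$ is simple. Its normalized eigenvector $\psi$ is therefore continuous in $k'$, has charge $0$, and is an eigenvector of the whole commuting family. Being positive, it is the Perron–Frobenius vector for every physical $q$.

As $k'\to0$, (2) gives $\overline W(n)\to\delta_{n,0}$. It also gives $W\to W^0>0$, where
$$\frac{W^0(n)}{W^0(n-1)}=\mathrm{const}\cdot\frac{\sin((\pi n+\theta_p)/N)}{\sin((\pi n+\theta_q)/N)}\qquad(n=1,\dots,N).$$
This ratio increases strictly with $n$. Since $W^0(0)=W^0(N)=1$, we get $W^0(n)<1$ for $0<n<N$. So $T(q)$ tends to a translation times a diagonal matrix whose entries equal $1$ on the constant configurations and are smaller than $1$ elsewhere. Every limit point of $\psi$ is then supported on the constant configurations, and the eigenvalue $\tau$ of $\psi$ tends to $(t-1)^L$.

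Thus $\psi$ defines a continuous path in $\mathcal S$ that starts at a regular point. By Step 2 the whole path is regular. $\square$

## 5 The free energy

For $|\lambda_p|,|\lambda_q|<1$ put
$$A_{pq}=\sum_{j=1}^{N-1}(N-j)\,g_p(\omega^jt_q),\qquad B_{pq}=\frac12\sum_{j=1}^{N-1}(N-2j)\,\big\langle g_p(\omega^j\Delta)\big\rangle_{\lambda_q}.$$

**Theorem 3 (Main Theorem).** *Let $N\ge2$, $0<k<1$ and $-\pi<\theta_p<\theta_q<0$. Then*
$$\begin{aligned}N\log\kappa={}&\frac N2\log N+\sum_{j=1}^{N-1}j\,\log\left|\frac{(x_p-\omega^jy_q)(t_p-\omega^jt_q)}{(x_q-\omega^jy_p)(x_p-\omega^jx_q)(y_p-\omega^jy_q)}\right|\\&+\mathrm{Re}\,\big(A_{pq}-A_{qp}-B_{pq}\big).\end{aligned}\tag{21}$$
*Suppose in addition that $\theta_q>-\pi/2$, which can always be arranged by (3). Then for large even $L$ and every charge $Q$, the matrix $T(q)$ has an eigenvalue $\Lambda_Q$ of charge $Q$ with*
$$|\Lambda_Q|=\kappa^L\big(1+O(e^{-cL})\big),$$
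*and $\Lambda_0$ is the Perron–Frobenius eigenvalue.*

**Remark.** Formula (21) is Baxter's double integral formula [B90], [B03], with the normalization factor written out. The Wiener–Hopf factorization in Subsection 5.2 also follows his calculation.

In the rest of this section, $\Lambda$ is the eigenvalue of $T$ that belongs to a regular $\tau$.

### 5.1 Inversion relations

Cut the $\lambda$-sphere along $[0,k']$ and $[1/k',\infty]$, and define $x,y$ by the principal roots in (1). This identifies the cut sphere with an annulus $\Omega\subset\mathcal C$. On $\Omega$ we have $t\in\Sigma$, and $S$ acts by $\lambda\mapsto1/\lambda$. The physical rapidities with $-\pi/2<\theta_q<0$ lie in $\Omega$.

On the lower edge of the slit $[0,k']$ we have $t=\omega^{-1/2}s$ with $s\in[0,\infty]$, and $U$ carries this edge to the upper edge. By (4), $E$ has no zero on the closure $\overline\Omega\subset\mathcal C$. Hence $\Lambda$ is holomorphic there.

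**Proposition 2.** *There is a constant $C$ with $|C|=N^L$ such that*
$$\Lambda(q)\Lambda(Sq)=\frac{C\,D_{N-1}(t)}{E(q)^L},\qquad \Lambda(q)\Lambda(Rq)=C\,\frac{\alpha(\lambda)^L+z(t)D_{N-2}(\omega^{1/2}t)}{E(q)^L\,\bar a(q)^L}.\tag{22}$$
*In particular, $\Lambda$ has no zero on $\overline\Omega$.*

Relations of this kind hold for all eigenvalues [BBP]. For regular ones there is a short proof.

**Proof.** Since $D_{N-1}\not\equiv0$, the matrix $\mathcal J(q)$ generically has rank $N-1$. Hence
$$\Lambda(U^iq)\Lambda^*(U^jq)=\gamma(q)\,(\mathrm{adj}\,\mathcal J)_{ij}$$
for a meromorphic function $\gamma$, and $\gamma(Uq)=\gamma(q)$. Consider
$$F(q):=\frac{\Lambda(q)\Lambda(Sq)E(q)^L}{D_{N-1}(t)}=\gamma(q)\big[(y_p-x)E(q)\big]^L .$$
The first expression is invariant under $S$, and the second under $U$.

By regularity, $D_{N-1}$ has degree exactly $(N-1)L$ and has no zero in $\overline\Sigma$. So $F$ has no pole on $\overline\Omega$. Every orbit of the group generated by $U$ and $S$ meets $\overline\Omega$, so $F$ is a constant $C$. This is the first relation, and the second follows from (13).

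For $j\ne0$ we have $\bar a(U^jp)=y_p(y_p-\omega^jx_p)$. Hence (6) gives $\alpha(\lambda_p)/\bar a(p)=E(p)/N$. At $q=p$ the second relation therefore reads $\Lambda(p)=CN^{-L}$. Since $T(p)$ is a translation, $|C|=N^L$. $\square$

### 5.2 The limiting function

With products over $j=1,\dots,N-1$, put
$$V(x)=\prod\Big[\frac{x_p-\omega^{j-1}x}{y_p-\omega^jx}\Big]^{N-j},\qquad \overline V(y)=\prod\Big[\frac{x_p-\omega^jy}{y_p-\omega^jy}\Big]^{j},$$
$$P(t)=\prod\Big[\frac{e^{g(\omega^jt)}}{t_p-\omega^{j-1}t}\Big]^{N-j},\qquad \overline P(t)=\prod\Big[\frac{e^{g(\omega^jt)}}{t_p-\omega^jt}\Big]^{j}.$$
Let $h$ be a continuous logarithm of $\overline P/P$ on $t>0$, and let $H(\lambda)=\frac12\langle h(\Delta)\rangle_\lambda$. The function $h(\Delta(\vartheta))$ is even, periodic and real analytic. So $H$ is holomorphic on the closed unit disc, and $H(\lambda)+H(1/\lambda)=h(t)$ for $|\lambda|=1$. The two formulas
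$$K(q):=N^{N/2}\Big|\frac{\lambda_p}{k'}\Big|^{\frac{N-1}2}V(x)\overline V(y)\times\begin{cases}P(t)\,e^{H(\lambda)}&(|\lambda|\le1)\\ \overline P(t)\,e^{-H(1/\lambda)}&(|\lambda|\ge1)\end{cases}$$
therefore agree on the unit circle and define one meromorphic function on $\overline\Omega$. We write $b=ae^{-g(t)}$ and $\bar b=\bar ae^{-g(t)}$.

**Proposition 3.** *The function $K$ has no zeros or poles on $\overline\Omega$, and*
$$|K(q)K(Sq)|=\Big|\frac N{E(q)}\exp\sum_{j=1}^{N-1}g(\omega^jt)\Big|^N.\tag{23}$$
*On the lower edge of $[0,k']$,*
$$K(Uq)=b(Uq)^NK(q),\qquad K(Rq)=\bar b(q)^{-N}K(Sq).\tag{24}$$
*For physical $q$ with $-\pi/2<\theta_q<0$, the value $\log|K(q)|$ equals the right side of (21).*

**Proof.** Let $|\lambda|\le1$. The factors $V(y)$ and $\overline V(y)$ are holomorphic and nonzero functions of $\lambda$ on the whole disc. The remaining factors of $K(q)$ and $K(Sq)$, apart from $e^{\pm H}$, are
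$$V(x)P(t)=\prod_{j=1}^{N-1}b(U^jq)^{j-N},\qquad \overline V(x)\overline P(t)=\prod_{j=1}^{N-1}\bar b(U^jq)^{-j}.\tag{25}$$
A factor $x_p-\omega^ix$ or $t_p-\omega^it$ can vanish only at $\lambda=\lambda_p$. There $y=y_p$, so the two vanish together, and (5) shows that their quotient is finite and nonzero. At $\lambda=0$ the products (25) are finite and nonzero because $e^{g(t)}\sim-t$. This proves the first assertion.

By (6) and (15), the product of $b$ over a $U$-orbit equals $1$, and so does that of $\bar b$. Replacing $q$ by $Uq$ in (25) then gives (24).

Next we have
$$V(x)\overline V(x)=\frac{(x_p^N-x^N)^{N-1}}{\prod_{j=1}^{N-1}(y_p-\omega^jx)^N},\qquad P(t)\overline P(t)=\frac{\exp N\sum_{j=1}^{N-1}g(\omega^jt)}{(t_p^N-t^N)^{N-1}}.$$
Together with the second identity in (5), these give (23).

Finally, up to an imaginary constant,
$$h(\Delta)=\sum_{j=1}^N\big(N-1-2(N-j)\big)\log(\Delta-\omega^jt_p)-\sum_{j=1}^{N-1}(N-2j)\,g(\omega^j\Delta).$$
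Using (15) with $p$ and $q$ exchanged, we get
$$\mathrm{Re}\,H(\lambda_q)=\frac{N-1}2\log\Big|\frac{k'(1-\lambda_p\lambda_q)^2}{k^2\lambda_p}\Big|-\mathrm{Re}\,(A_{qp}+B_{pq}).$$
By the first identity in (5),
$$V(x)P(t)=e^{A_{pq}}\Big(\frac k{1-\lambda_p\lambda_q}\Big)^{N-1}\prod_{j=1}^{N-1}\Big[\frac{t_p-\omega^jt}{x_p-\omega^jx}\Big]^j(y_p-\omega^jx)^{j-N}.$$
Multiplying the factors of $K$ and using $|y_p-\omega^jx|=|x-\omega^{N-j}y_p|$ gives the right side of (21). $\square$

### 5.3 Proof of Theorem 3

The function $f=\Lambda^N/K^L$ is holomorphic and nonzero on $\overline\Omega$. By (22), (23) and Theorem 2,
$$|f(q)f(Sq)|=|\rho_{N-1}(t)|^N=1+O(e^{-cL}),\tag{26}$$
locally uniformly in $\Omega$.

Now put $w(q)=f(q)/f(Sq)$. Let $q$ lie on the lower edge of $[0,k']$, with $t=\omega^{-1/2}s$. Multiply the first relation of (22) at $q$ by the same relation at $Uq$, and divide by the square of the second relation. Using $E(q)\bar a(q)=E(Uq)a(Uq)$ and (15), we obtain
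$$\frac{\Lambda(Uq)\Lambda(Sq)}{\Lambda(q)\Lambda(Rq)}=\big[b(Uq)\bar b(q)\big]^L\ \frac{\rho_{N-1}(\omega^{1/2}s)\,\rho_{N-1}(\omega^{-1/2}s)}{\big(1+\omega^QY_0^L\rho_{N-2}(s)\big)^2}.$$
By (17), (18) and Theorem 2, the last fraction is $1+O(e^{-cL})$ uniformly in $s$. So (24) gives
$$w(Uq)/w(q)=1+O(e^{-cL})$$
uniformly along the slit. This ratio equals $1$ at both ends of the slit, since the ends are fixed by $U$. Because $w(Sq)=1/w(q)$, the jump across the other slit satisfies the same estimate.

It follows that $w$ has winding number zero around the annulus. Hence $\log w$ is single valued, continuous on $\overline\Omega$, and has jumps $O(e^{-cL})$ across the two slits. We may take $\log w=0$ at $\lambda=1$, since this point is fixed by $S$. Cauchy's formula gives
$$\log w(\lambda)=\frac1{2\pi i}\int_{[0,k']\cup[1/k',\infty)}\big(\log w(\ell+i0)-\log w(\ell-i0)\big)\Big(\frac1{\ell-\lambda}-\frac1{\ell-1}\Big)d\ell .$$
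So $\log w=O(e^{-cL})$ locally uniformly in $\Omega$. Together with (26), this yields
$$|\Lambda(q)|^N=|K(q)|^L\big(1+O(e^{-cL})\big)\qquad(q\in\Omega).$$
By Theorem 2 and Proposition 3, all assertions follow for $\theta_q>-\pi/2$.

If $\theta_q\le-\pi/2$, then $\theta_p<-\pi/2$, and the reflection (3) leads to the case just treated. It remains to check that the right side of (21) is invariant under (3). The map $\theta\mapsto-\pi-\theta$ sends $(x,y,\lambda)$ to $(\omega^{-1}\bar x,\bar y,\bar\lambda)$, where the bar here denotes complex conjugation. Under (3):

- The quantities $\mathrm{Re}\,B_{pq}$, $|t_p-\omega^jt_q|$, $|x_p-\omega^jx_q|$ and $|y_p-\omega^jy_q|$ are unchanged.
- By (15), $\mathrm{Re}\,(A_{pq}-A_{qp})$ increases by $(N-1)\log|\lambda_q/\lambda_p|$.
- By (2), $\displaystyle\sum_jj\log\Big|\frac{x_p-\omega^jy_q}{x_q-\omega^jy_p}\Big|=\frac{N-1}2\log\Big|\frac{\lambda_q}{\lambda_p}\Big|+\sum_n\log W_{pq}(n)$, and this decreases by the same amount.

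This completes the proof. $\square$

**Corollary.** *The free energy is real analytic in $(k,\theta_p,\theta_q)$ for $0<k<1$ and $-\pi<\theta_p<\theta_q<0$. The free energy of the Fateev–Zamolodchikov model is obtained, for every $N$, as the limit $k\to0$ of (21).*

Indeed, the right side of (21) is analytic in that range, and $\kappa$ is continuous in the weights.

## 6 Discussion

Positivity of the weights was needed only to single out one continuous branch of the spectrum. The identification of that branch came from the factorized L-operator and Lemma 1. In particular, we did not have to locate the zeros of $\Lambda$ outside $\Omega$.

The $N$ nearly degenerate eigenvalues of Theorem 3 are what one expects of a phase with broken $\mathbf Z/N\mathbf Z$ symmetry. We have not shown that the rest of the spectrum is separated from them. We therefore make no claim about the order parameter, which was conjectured in [AMPT] and derived under analyticity assumptions in [B05]. The interfacial tensions of [B93] would require a version of Theorem 2 that allows finitely many zeros in the sector. The elliptic L-operator of [H] has a cyclic form attached to the Kashiwara–Miwa model, and it is natural to ask whether Lemma 1 has a counterpart there.

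## Appendix. Proof of Lemma 1

Let
$$d\nu=\mathrm{Re}\,\frac{1+\lambda_pe^{i\vartheta}}{1-\lambda_pe^{i\vartheta}}\,\frac{d\vartheta}{2\pi},\qquad v(t)=\int\log|\Delta-t|\,d\nu .$$
Then $\nu$ is a probability measure with bounded density. So $v$ is continuous on $\mathbf C$, harmonic off the positive axis, and invariant under conjugation. Moreover $v(t)-\log|t|\to0$ at infinity.

Put $s_p=\omega^{1/2}t_p$, which lies in $\Sigma$ by (4). Define
$$\Phi(w)=2\log|\mu_p|+\log|(w-s_p)(w-\bar s_p)|-v(\omega^{1/2}w)-v(\omega^{-1/2}w),$$
$$m_r(s)=\sum_{j\in I_r}\Phi(-\omega^js)\qquad(0\le r\le N).$$

Let $1\le r\le N-1$. For $s>0$, the points occurring in $Y_r(s)$ form a set that is symmetric under conjugation. The sum of the corresponding logarithms $\log(\Delta-t)$ is then real, and so
$$\log|Y_r(s)|=m_r(s)\qquad(0\le s\le\infty).$$
For $s\in\Sigma$, all the points $-\omega^js$ with $j\in I_r$ lie outside $\overline\Sigma$. Hence $m_r$ is harmonic in $\Sigma$ and continuous on $\overline\Sigma$. It is invariant under conjugation, and $m_r(\omega^{1/2}s)+m_r(\omega^{-1/2}s)=m_{r+1}(s)+m_{r-1}(s)$. Its boundary values are therefore
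$$m_r(\omega^{\pm1/2}s)=\tfrac12\big(m_{r+1}(s)+m_{r-1}(s)\big)\qquad(0\le s\le\infty).\tag{27}$$

We have $m_0=0$, and we can compute $m_N$ explicitly. For $s>0$, let $\lambda$ with $|\lambda|\le1$ correspond to $t^N=s^N$ in (1). Either $|\lambda|=1$, or $\lambda\in[-1,0]\cup[k',1]$. By (14) and Poisson's formula,
$$\int\log|\Delta^N-s^N|\,d\nu=\log\Big|\frac{k'(1-\lambda\lambda_p)(1-\lambda\bar\lambda_p)}{k^2\lambda}\Big|.$$
Using the last identity in (6), we obtain
$$m_N(s)=2\log|\lambda_p(s^N-t_p^N)|-2\int\log|\Delta^N-s^N|\,d\nu=2\log\Big|\frac{\lambda-\lambda_p}{1-\lambda\bar\lambda_p}\Big|.$$
For real $\lambda$, the last relation in (4) gives
$$|\lambda-\lambda_p|^2-|\lambda_p|^2|1-\lambda\lambda_p|^2=(1-|\lambda_p|^4)\,\lambda(\lambda-k').\tag{28}$$
Consequently
$$2\log|\lambda_p|\le m_N\le0\quad\text{on }[0,\infty],$$
with equality on the left at $s=0$ and $s=\infty$. At these two points $m_r=\frac rN m_N<0$ for $r\ge1$.

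By (27) and the maximum principle, the sequence $\max_{[0,\infty]}m_r$ is convex in $r$, and the sequence $\min_{[0,\infty]}m_r$ is concave. Therefore
$$\frac{2r}N\log|\lambda_p|\le m_r\le0\quad\text{on }[0,\infty].\tag{29}$$
For $1\le r\le N-1$, (27) and (29) show that $m_r\le0$ on the boundary of $\Sigma$. Since $m_r$ is negative at $0$ and $\infty$, the strong maximum principle gives $m_r<0$ on $[0,\infty]$. Thus $|Y_r|<1$.

It remains to treat $Y_0$. In (16) we have $\lambda\in[0,k']$, so (28) gives $|Y_0Y_{N-1}|\le|\lambda_p|^2$. By (29), $|Y_{N-1}|\ge|\lambda_p|^{2(N-1)/N}$. Hence $|Y_0|\le|\lambda_p|^{2/N}<1$. $\square$
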